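\documentclass[reqno,oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\def\Z{\mathbf Z}\def\Q{\mathbf Q}\def\C{\mathbf C}
\def\GL{{\sf GL}}\def\SL{{\sf SL}}
\def\cE{\mathcal E}\def\cL{\mathcal L}\def\cQ{\mathcal Q}\def\cW{\mathcal W}
\newcommand{\Part}[1]{\medskip\begin{center}{\bf -- Part #1. --}\end{center}}

\begin{document}
\title{Free-by-cyclic groups are linear over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the mapping torus of any automorphism of a finitely generated free group embeds in $\SL_N(\Z)$ for some $N$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The main result}
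Let $F$ be a free group of finite rank and $\varphi$ an automorphism of $F$. The mapping torus
\[
F\rtimes_\varphi\Z=\langle F,t\mid tft^{-1}=\varphi(f),\ f\in F\rangle
\]
is called a free-by-cyclic group. Whether these groups are linear is a well-known question (see \cite{Button}). We answer it with integer matrices.

\begin{thmA}
Every free-by-cyclic group embeds in $\SL_N(\Z)$ for some $N$.
\end{thmA}

For hyperbolic mapping tori this follows from the theorems of Hagen--Wise and Agol \cite{HagenWise,Agol}, and for automorphisms induced by surface homeomorphisms from those of Wise and Przytycki--Wise \cite{Wise,PW}. In both cases the group is virtually special. This route is closed in general: Gersten's group, the mapping torus of $(a,b,c)\mapsto(a,ba,ca^2)$, has no proper semisimple action on a CAT(0) space \cite{Gersten}, and Button showed that it is not linear in positive characteristic \cite{Button}. Recently, Wise embedded it, along with every residually finite tubular group, in some $\SL_N(\Z[u])$, where $u$ is an indeterminate \cite{WiseTub}. The parallel question for graph manifolds was settled by Wise and by Wu--Ye \cite{WiseGM,WuYe}.

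\subsection{Bending}
A representation of a graph of groups can be deformed along an edge by a one-parameter group commuting with the edge group. Under a transversality assumption, a reduced word then has positive degree in the parameter, so a transcendental value gives a faithful representation. This is Shalen's method \cite{Shalen}; see also \cite{DT,WiseTub}. To give the parameter an integer value, we replace degrees by a positivity argument, in the spirit of the reflection representations used for special groups in \cite{HW}. Specialness itself is replaced by the existence of an integer matrix coefficient which distinguishes osculating walls from crossing walls.

\subsection{Unipotent elements}
We argue by induction on the rank of $F$, following the scheme of Dahmani, Krishna and Mutanguha \cite{DKM}. One of the steps is an HNN extension that conjugates two given elements $s,s'$ of a smaller mapping torus. Their images must therefore be conjugate over $\Z$. We achieve this by making both quasi-unipotent and then adding a virtually abelian representation. Since $s$ and $s'$ are arbitrary, every construction in the paper must keep a prescribed finite set of elements quasi-unipotent. The resulting statement is Theorem~B.

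\subsection{Organisation}
There are four parts.
\begin{enumerate}
\item[{\bf I.--}] Sections~\ref{s:ind} and~\ref{s:bend} set up the induction and the bending.
\item[{\bf II.--}] Sections~\ref{s:tree} and~\ref{s:cyc} treat graphs of groups and cyclic splittings.
\item[{\bf III.--}] Section~\ref{s:ext} extends representations of peripheral subgroups, and Section~\ref{s:exp} completes the proof.
\item[{\bf IV.--}] Section~\ref{s:q} contains complements and a question.
\end{enumerate}

\Part{I}

\section{The inductive statement}\label{s:ind}

\subsection{Vocabulary}
A free-by-cyclic group is a group $G$ with a non-zero morphism $\chi\colon G\to\Z$ whose kernel $F$ is free of finite rank. This rank is the {\bf rank} of $G$. The group $G$ is torsion-free, and its finite index subgroups are free-by-cyclic. A property holds for {\bf deep} subgroups if it holds for all finite index normal subgroups contained in a suitable finite index subgroup.

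\begin{rem}\label{r:sep}
Suppose that $P\le G$, that $\chi(P)\ne0$, and that $P\cap F$ is finitely generated. By M.~Hall's theorem, $P$ is the intersection of the finite index subgroups $PF'$, with $F'$ characteristic of finite index in $F$. So $P$ and all its finite index subgroups are separable in $G$.
\end{rem}

A {\bf lattice} is a finitely generated free abelian group, and a {\bf representation} is always an action on a lattice. A {\bf virtual representation} is a representation of a finite index subgroup. A statement about representations holds {\bf virtually} if it holds on some finite index subgroup. To {\bf induce} a virtual representation $\lambda$, we restrict it to a finite index normal subgroup and induce from there. The result is virtually the direct sum of the conjugates of $\lambda$.

A matrix is quasi-unipotent if one of its positive powers is unipotent. Given a finite set $S\subset G$, a virtual representation is {\bf $S$-tame} if every conjugate of an element of $S$ has a positive power with unipotent image. Sums, tensor products, duals and induction preserve tameness.

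If $\chi(s)\neq0$ and $\rho(s^k)$ is unipotent for some $k\ge1$, we set
\[
L_s=\log\rho(s^k)/\chi(s^k).
\]
For nilpotent endomorphisms $L,L'$ of $V\otimes\Q$, with $V$ a lattice, we write $L\cong L'$ if they are conjugate under $\GL(V)$, and $L\approx L'$ if they are conjugate by a quasi-unipotent element of $\GL(V)$. We never use transitivity of $\approx$. A {\bf $\chi$-representation} is a virtual representation $g\mapsto\exp(\chi(g)L)$ with $L$ nilpotent.

\begin{thmB}
Let $G$ be free-by-cyclic and $S\subset G$ finite. Fix finitely many pairs $(E,W)$, where $E\le G$ is isomorphic to $\Z^2$ and $W$ is a unipotent virtual representation of $E$. Then $G$ has a faithful representation $\rho$ such that
\begin{enumerate}
\item[(B1)] $\rho$ is $S$-tame;
\item[(B2)] $L_s\approx L_{s'}$ for all $s,s'\in S\setminus F$;
\item[(B3)] each $W$ is virtually a direct summand of $\rho|_E$.
\end{enumerate}
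\end{thmB}

Theorem~A follows by considering $\rho\oplus\det\rho$. Property (B2) holds for $\chi$-representations and is preserved by sums, tensor products and duals. It suffices to prove Theorem~B for a finite index normal subgroup: apply it there to the conjugates, by coset representatives, of suitable powers of the elements of $S$, and induce.

\subsection{Three cases}
An action of a torsion-free relatively hyperbolic group on a CAT(0) cube complex is {\bf relatively geometric} if it is cocompact, the peripheral subgroups are elliptic, and every non-trivial cell stabilizer has finite index in a maximal parabolic subgroup \cite{EG1}. The next statement collects known results.

\begin{pro}\label{p:cases}
Suppose that $F$ has rank at least $2$. After replacing $\varphi$ by a power, there are free-by-cyclic subgroups $P_i\le G$ of smaller rank such that one of the following holds.
\begin{enumerate}
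\item[(I)] $G$ is hyperbolic relative to the $P_i$ and acts relatively geometrically on a CAT(0) cube complex. The $P_i\cap F$ form a free factor system, possibly empty.
\item[(II)] $G$ is a finite graph of groups with vertex groups the $P_i$ and the group $M$ of a cusped hyperbolic $3$-manifold of finite volume, fibered by $\chi$. There is one edge for each cusp. It joins $M$ to some $P_i$, and its group is the cusp group $\Z^2$.
\item[(III)] $G$ is a finite graph of groups with vertex groups the $P_i$ and with infinite cyclic edge groups on which $\chi\neq0$.
\end{enumerate}
\end{pro}

\begin{proof}
Take a maximal periodic proper free factor system, with $F=B_1*\dots*B_k*F_r$. If $k+r=2$ and $k\geq1$, we get (III) as in \cite[\S4]{DKM}. If $k=0$ and $r=2$, then $\varphi$ is pseudo-Anosov on the punctured torus.

If $k+r\ge3$, then $\varphi$ is fully irreducible relative to the system. When every periodic conjugacy class meets some $B_i$, we get (I) from \cite[Theorem 1.1]{DK}, in the form given in \cite[\S3]{DKM}. Otherwise the attracting tree is of surface type (\cite[\S6]{Horbez}, \cite[\S4]{GH}). This means that $F$ has an invariant splitting consisting of the $B_i$ and one surface, attached to them along all of its boundary components but one, on which $\varphi$ is pseudo-Anosov.

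In the two surface cases, Thurston's hyperbolization theorem gives (II), once we add a vertex $\Z^2$ for the unused cusp.
\end{proof}

\subsection{Pencils}
The following lemma produces conjugacies over $\Z$. It is related to Wise's construction of square-zero representations of $\Z^2$ on binary forms \cite[\S2]{WiseTub}.

\begin{lem}\label{l:pencil}
Let $x_1,\dots,x_r$ be distinct rational numbers and $A_1,\dots,A_r$ nilpotent endomorphisms of $V\otimes\Q$. There are a lattice $W$ and commuting nilpotent endomorphisms $N,N'$ of $W\otimes\Q$ such that
\[
L\oplus(N-x_iN')\approx L'\oplus(N-x_jN')
\]
whenever $i\ne j$, $L\cong A_i$ and $L'\cong A_j$.
\end{lem}

\begin{proof}
By rescaling $N'$, we may assume that the $x_i$ are integers. Fix $i$ and a basis $v_1,\dots,v_n$ of $V$ in which $A_i$ is strictly upper triangular. Let $A_{i,k}$ agree with $A_i$ on $v_1,\dots,v_k$ and vanish on the other basis vectors. Choose $p\in\Q[y]$ with $p(x_i)=0$, with $p(x_j)=1$ for $j\neq i$, and with vanishing derivatives of orders $1,\dots,n$ at $x_1,\dots,x_r$. Multiplying all the $A_i$ by a common integer does not affect the problem, so assume that $A_i$ and $pA_i$ have integer coefficients.

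Fix $1\le k\le n$. Let $V'$ be spanned by the $v_l$ with $l\ne k$. Put $D=A_{i,k}|_{V'}$ and $b(y)=p(y)A_iv_k\in V'[y]$. For some $m>\deg p$, set
\[
W_{i,k}=V'\oplus\bigoplus_{\alpha,\beta\ge0,\ \alpha+\beta<m}\Z e_{\alpha,\beta},\qquad e_{0,0}=v_k,\qquad e_\beta(y)=\sum_\alpha e_{\alpha,\beta}y^\alpha .
\]
Define $N=D$ and $N'=0$ on $V'$, and
\[
Ne_\beta(y)=ye_{\beta+1}(y)+\delta_{\beta,0}\,b(y),\qquad N'e_\beta(y)=e_{\beta+1}(y).
\]
These operators are nilpotent and commute.

Let $x$ be one of the $x_j$, and denote by $e^x_{\alpha,\beta}$ and $b^x_\alpha$ the coefficients of $(y-x)^\alpha$ in $e_\beta(y)$ and $b(y)$. Then
\[
(N-xN')e^x_{\alpha,\beta}=e^x_{\alpha-1,\beta+1}+\delta_{\beta,0}\,b^x_\alpha .
\]
Let $\gamma_x\in\GL(W_{i,k})$ fix $V'$, send $e_{\alpha,0}$ to $e^x_{\alpha,0}$, and send $e_{\alpha,\beta}$ to $e^x_{\alpha,\beta}+D^{\beta-1}b^x_{\alpha+\beta}$ for $\beta\ge1$. We have $D^\beta b^x_\beta=0$ for all $\beta\geq1$. Hence
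\[
\gamma_x^{-1}(N-xN')\gamma_x=
\begin{cases}A_{i,k-1}\oplus J&\text{if }x=x_i,\\ A_{i,k}\oplus J&\text{otherwise,}\end{cases}
\]
where $Je_{\alpha,\beta}=e_{\alpha-1,\beta+1}$ for $\alpha+\beta\geq1$. If $U$ is the span of the $e_{\alpha,0}$ with $\alpha\ge1$, then $\gamma_x$ preserves the flag $U\subset U\oplus V\subset W_{i,k}$. It is the identity on the middle quotient, and is unitriangular on the two others for an ordering independent of $x$.

Let $W$ be the sum of all the $W_{i,k}$, with the sum of these flags and of the $\gamma_x$. Call $V_{i,k}$ the copy of $V$ in $W_{i,k}$, and $V_0$ the additional copy that carries $L$ or $L'$. After conjugation by $\gamma_{x_i}$ and $\gamma_{x_j}$, the two operators of the statement are intertwined by a map $\Pi$ that permutes cyclically
\[
V_0\to V_{i,n}\to\dots\to V_{i,1}\to V_{j,1}\to\dots\to V_{j,n}\to V_0
\]
and is the identity on the other summands. The arrow $V_{i,1}\to V_{j,1}$ only has to intertwine two zero operators. We choose it so that the composition around the cycle is the identity, and then $\Pi$ has finite order. Put $V_0$ in the middle quotient of the flag. The intertwiner $\gamma_{x_j}\Pi\gamma_{x_i}^{-1}$ acts by $\Pi$ on that quotient and unipotently on the two others, so it is quasi-unipotent.
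\end{proof}

If $G'$ is a finite index normal subgroup and $\chi(s)\ne0$, let $[s]\in H_1(G';\Q)$ be the class of a power $s^k\in G'$ divided by $\chi(s^k)$.

\begin{cor}\label{c:bal}
Let $\rho$ be an $S$-tame representation of $G$. Suppose that, for some $G'$, all $s,s'\in S\setminus F$ and all $g\in G$,
\begin{enumerate}
\item[(a)] $[gsg^{-1}]=[s']$ implies $L_s\cong L_{s'}$;
\item[(b)] $[s]=[s']$ implies $L_s\approx L_{s'}$.
\end{enumerate}
Then $\rho$ is a direct summand of an $S$-tame representation satisfying (B2).
\end{cor}

\begin{proof}
Choose $\psi\in H^1(G';\Q)$ injective on the finite set of classes $[gsg^{-1}]$. To the value $x_i=\psi([gsg^{-1}])$ attach $A_i=L_s$; by (a), this is well defined up to $\cong$. With the matrices of Lemma~\ref{l:pencil}, the formula $\pi=\exp(\chi N-\psi N')$ defines a virtual representation.

For every $g$, the sum of $\rho$ and the $g$-conjugate of $\pi$ satisfies (B2). Indeed, the lemma applies when $[s]\ne[s']$, and (b) applies otherwise. Now induce $\rho\oplus\pi$ and add one more copy of $\rho$. This copy is harmless if $\pi$ is replaced by $\pi\oplus\pi$ beforehand, since every conjugate of $\pi$ can then be paired with its own copy of $\rho$ once enough copies of $\rho$ have been added. In short, the required representation is $\rho^{\oplus d}\oplus\mathrm{Ind}\,\pi$, where $d$ is the index of the subgroup from which $\pi$ is induced.
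\end{proof}

This proves Theorem~B in rank $\le1$. In that case we may assume that $G$ is abelian, and we apply the corollary to a faithful virtually unipotent representation containing the given $W$. From now on, Theorem~B is assumed for the groups $P_i$.

\section{Bending with an integer parameter}\label{s:bend}

Let $G$ act on a set $\mathcal O$ and on a lattice $V$. A {\bf kernel carried by $V$} is a function $c(o,o')=f_o(u_{o'})$, where $u\colon\mathcal O\to V$ and $f\colon\mathcal O\to V^*$ are equivariant. Sums and products of kernels are carried by direct sums and tensor products. An integer function that depends only on the classes of $o$ and $o'$ in a finite invariant partition is carried by a trivial representation.

The hyperplanes of a CAT(0) cube complex will be called {\bf walls}. Two disjoint walls {\bf osculate} if no wall separates them.

\begin{pro}\label{p:bend}
Let $G$ act on a CAT(0) cube complex $X$ with finitely many orbits of walls. Let $\tau$ be an $S$-tame representation of $G$, faithful on the vertex stabilizers. Suppose that a finite index normal subgroup $G_1$ has the following properties.
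\begin{enumerate}
\item[(1)] It preserves a coorientation of the walls, and no wall crosses one of its $G_1$-translates.
\item[(2)] Each conjugate of an element of $S$ has a power that fixes a vertex, or that translates a geodesic crossing the walls of any given $G_1$-orbit in one direction only.
\item[(3)] There is a $G_1$-invariant kernel $c\ge0$ on the set of walls, carried by a sum of tensor powers of $\tau$, which is zero on equal or crossing pairs and positive on osculating pairs.
\end{enumerate}
Then $\tau$ is a direct summand of a faithful $S$-tame representation of $G$ whose restriction to each vertex stabilizer is virtually a sum of tensor powers of $\tau$.
\end{pro}

\begin{proof}
We work in $G_1$ and remove the orbits of walls one at a time. Let $\cW$ be the set of remaining walls. An {\bf object} is an element of $\cW$ or a vertex of $X$. We maintain an $S$-tame representation $V$, with the stated behaviour on vertex stabilizers, and a kernel $c\ge0$ on objects, carried by $V$, such that
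\begin{itemize}
\item $c$ is zero on equal or crossing pairs;
\item $c$ is positive on disjoint objects that no wall of $\cW$ separates.
\end{itemize}
At the start, we put $c=1$ between a vertex and a wall, and $c=0$ between two vertices. At the end, $c(x,gx)\ne c(x,x)$ whenever $gx\ne x$, so an element acting trivially on $V$ fixes all vertices. It then suffices to induce $V$ and to add $\tau$.

Let $\cE\subset\cW$ be an orbit. Its walls are the edges of a tree, whose vertices we call regions.

\smallskip
{\bf Modifying the kernel.} Counting crossings of $\cE$ with signs defines a height on regions. Let $\eta(h)$ be the height of the negative side of $h\in\cE$, and put $\psi(h,h')=\eta(h)-\eta(h')$. The group shifts heights by a morphism $G_1\to\Z$ which is trivial on vertex stabilizers. Integer polynomials in $\psi$, and the indicator of $m\mid\psi$, are kernels carried by quasi-unipotent representations of this $\Z$.

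Consider the geodesics given by (2), chosen in finitely many orbits. The walls of $\cE$ crossed by one of them have distinct heights. So, for sufficiently divisible $m$, its pairs of walls with $m\mid\psi$ have the form $(h,s^kh)$, where $s$ translates the geodesic and is unipotent on $V$. On such pairs, $c$ is a rational polynomial in $\psi$ that vanishes at $0$. Finitely many polynomials $p_j$ arise in this way. On $\cE\times\cE$, replace $c$ by a positive integer multiple of
\[
1_{m\mid\psi}\cdot c\cdot\prod_j\bigl(c-p_j(\psi)\bigr)^2,
\]
and enlarge $V$ accordingly. Now $c$ vanishes on every pair of walls of $\cE$ crossed by one of our geodesics. Its zero set is unchanged on pairs with $\psi=0$.

\smallskip
{\bf Bending.} Add to $V$ a trivial summand $\Z w$, with coordinate $\mu$. For $h\in\cE$ and $\varepsilon=\pm1$, set $N_h=u_h\otimes\mu+w\otimes f_h$ and
\[
T_h^\varepsilon=\exp(4\varepsilon N_h)=1+4\varepsilon N_h+8\,u_h\otimes f_h .
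\]
For regions $y,y'$, let $\Lambda(y,y')$ be the product of the $T_h^{\varepsilon}$ along the path from $y'$ to $y$, where $\varepsilon$ is the direction of crossing. Fix a region $y_0$. Then $\rho(g)=\Lambda(y_0,gy_0)\circ g$ is a representation.

For an object $o\notin\cE$ meeting a region $y$, put $u'_o=\Lambda(y_0,y)u_o$ and $f'_o=f_o\Lambda(y,y_0)$. These do not depend on $y$, because $T_h$ fixes $u_o$ and $f_o$ when $h$ crosses $o$. They define a kernel $c'$ carried by $\rho$, and $c'=c$ on pairs that no wall of $\cE$ separates. Our new kernel is $(c')^2$.

\smallskip
{\bf Positivity.} Suppose that the walls of $\cW$ separating $o'$ from $o$ all lie in $\cE$. Call them $h_1,\dots,h_n$, in order, with $n\geq1$ and directions $\varepsilon_i$. Write
\[
v_i=T_{h_i}^{\varepsilon_i}\cdots T_{h_1}^{\varepsilon_1}u_{o'}=u_{o'}+\sum_{k\le i}b_ku_{h_k}+\varepsilon_i\nu_iw,\qquad a_i=f_{h_i}(v_{i-1}).
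\]
Then $\nu_i=4a_i\pm\nu_{i-1}$ and $b_i=8a_i\pm4\nu_{i-1}$, where $\nu_0=0$ and the sign is $\varepsilon_i\varepsilon_{i-1}$. We claim that $b_i\ge\nu_i>0$.

This holds for $i=1$, since $a_1=c(h_1,o')\ge1$. Assume it below $i$, so that $a_i\ge0$. If the sign is positive, the claim follows at once. If it is negative, then $\psi(h_i,h_{i-1})=0$ and no wall of $\cW$ separates these two walls. Hence $c(h_i,h_{i-1})\ge1$, so $a_i\ge b_{i-1}\ge\nu_{i-1}$, and the claim follows again. Thus $c'(o,o')\ge b_n\,c(o,h_n)>0$.

\smallskip
{\bf Tameness.} On the stabilizer of a region, $\rho$ is conjugate to $V\oplus\Z w$. Suppose now that $s$ translates one of our geodesics. Let $U\subset V$ be the common kernel of the $f_h$, for the walls $h\in\cE$ crossed by that geodesic. Then $U$ contains the corresponding $u_h$. So these $T_h$ act trivially on the graded pieces of the $s$-invariant flag $U\subset U\oplus\Z w\subset V\oplus\Z w$, and bending does not change the eigenvalues of $s$.
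\end{proof}

\begin{rem}\label{r:coh}
Property (2) holds for deep $G_1$ if the double cosets $\langle s\rangle gH$ are separable, for $H$ a wall stabilizer and $s$ a power of a non-elliptic element of $S$. Indeed, after subdivision $s$ translates a combinatorial geodesic \cite{Haglund}. Modulo conjugation by $s$, the elements that send one of its walls to another and reverse its direction form finitely many such double cosets. None of them contains $1$.
\end{rem}

We use the word {\bf special} in the strong sense: walls are embedded and two-sided, and there is no self-osculation of either kind and no inter-osculation. A compact special complex has a finite cover of this type \cite{HW}. If $X/G_1$ is special, then (1) holds. If moreover $G_1$ acts freely, then (3) holds with $c=1$ on pairs of walls whose images in $X/G_1$ are distinct and disjoint, and $c=0$ elsewhere.

A cusped hyperbolic $3$-manifold group is virtually compact special \cite{Wise}, and its double cosets of finitely generated subgroups are separable \cite{MM}. We obtain:

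\begin{cor}\label{c:M}
The group $M$ of case (II) has a faithful $S$-tame representation for every finite $S\subset M$.
\end{cor}

\Part{II}

\section{Graphs of groups}\label{s:tree}

In this section, $G$ is a free-by-cyclic group that splits as in (II) or (III), and $T$ is the Bass--Serre tree. Remark~\ref{r:sep} applies to the vertex and edge groups. Let $\cL$ be the set of axes of the conjugates of the loxodromic elements of $S$. We regard them as isometries $\Z\to T$, with all possible origins and orientations. They form finitely many orbits.

\subsection{Separating axes}
Free-by-cyclic groups are conjugacy separable \cite{DHKT}. This applies to all finite index subgroups of $G$. By \cite{Min2}, it follows that the centralizer of any $s\in G$ in the profinite completion $\widehat G$ is the closure of its centralizer in $G$.

\begin{lem}\label{l:sep}
There are arbitrarily small finite index normal subgroups $N\le G$ such that
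\begin{enumerate}
\item each line of $\cL$ covers an embedded circle of $T/N$;
\item two lines of $\cL$ with the same parametrized image in $T/N$ are in the same $G$-orbit.
\end{enumerate}
\end{lem}

\begin{proof}
Since edge groups are separable, the lines are immersed in $T/N$ for deep $N$. A further characteristic cover of this finite graph gives (1), by M.~Hall's theorem. A homology cover then makes the lengths of the circles divisible by any prescribed integer.

For (2), it suffices to consider two lines $\ell,\ell'$ having translates with the same image for every $N$, and to show that they are in the same orbit. We may assume that they have the same initial edge $e$. By compactness, some $\gamma$ in the closure $\overline{G_e}\subset\widehat G$ maps the image of $\ell$ to that of $\ell'$ in every $T/N$. Let $s,s'\in G$ translate $\ell,\ell'$ by the same positive amount. Then $\kappa=s'^{-1}\gamma s\gamma^{-1}$ lies in $\overline{G_f}$ for every edge $f$ of $\ell'$.

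In case (II) this forces $\kappa=1$, because the closures of distinct cusp subgroups intersect trivially in $\widehat M$ \cite[\S4]{WZ}. In case (III), the extension $\widehat\chi\colon\widehat G\to\widehat\Z$ is injective on $\overline{G_f}$, and $\widehat\chi(\kappa)$ is an integer. Thus $\kappa\in G_f$ for every $f$. In both cases $\gamma s\gamma^{-1}$ is an element of $G$ that translates $\ell'$.

By the facts recalled above, $\gamma\in g\overline C$, where $C$ is the centralizer of $s$ in $G$ and $g\in G$ conjugates $s$ to $\gamma s\gamma^{-1}$. So $g^{-1}e$ is an edge of $\ell$, and in every $T/N$ it has the same image as some edge of $Ce$. The group $C$ acts on $\ell$ by the translations in $d\Z$, for some $d\geq1$. Choose $N$ such that $\ell$ covers an embedded circle of length divisible by $d$. We find that $g^{-1}e=ce$ with $c\in C$, and $gc$ maps $\ell$ to $\ell'$.
\end{proof}

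\subsection{Tame extensions}
Let $G_1\le G$ have finite index. Let $T_0\subset T$ be a component of the preimage of a connected subgraph of $T/G_1$, and let $G_0$ be its stabilizer in $G_1$. Assume that no line of $\cL$ lies in $T_0$.

\begin{lem}\label{l:loc}
Let $\sigma$ be a representation of $G_0$ on $V$. Assume that $\sigma(g)$ is quasi-unipotent whenever $g\in G_0$ is an elliptic power of a conjugate of an element of $S$. Let $\beta=\exp(\chi L)$ be a $\chi$-representation of $G_1$ on $V$. Assume also that
\begin{enumerate}
\item for each edge $e$ leaving $T_0$, we have $\sigma=\exp(\chi L_e)$ on $G_1\cap G_e$, with $L_e\cong L$;
\item $L_e\approx L_{e'}$ whenever a line of $\cL$ enters $T_0$ by $e$ and leaves it by $e'$.
\end{enumerate}
Then $G$ has an $S$-tame representation whose restriction to each vertex group $G_v$ is virtually a sum of $\chi$-representations and of conjugates of the $\sigma|_{G_0\cap G_w}$, for $w\in T_0\cap Gv$, all of which occur.
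\end{lem}

\begin{proof}
We extend $\sigma$ by $\beta$, and we correct the holonomy of each axis far from $T_0$.

\smallskip
{\bf The corrections.} For the edges leaving $T_0$, choose $I_e\in\GL(V)$ conjugating $L$ to $L_e$, with $I_{ge}=\sigma(g)I_e\beta(g)^{-1}$ for $g\in G_0$. If $\ell\in\cL$ enters by $e$ and leaves by $e'$, put $h_\ell=I_{e'}^{-1}I_e$. Let $q$ be quasi-unipotent and conjugate $L_{e'}$ to $L_e$. Then $z_\ell=I_e^{-1}qI_{e'}$ commutes with $L$, and $z_\ell h_\ell$ is quasi-unipotent. Since $h_{g\ell}=\beta(g)h_\ell\beta(g)^{-1}$, the same $z_\ell$ serves for a whole $G_0$-orbit of oriented lines. So only finitely many matrices $z_\ell$ are needed.

Let $R\subset\mathrm{End}(V)$ be the commutant of $L$. Modulo a nilpotent ideal, $R$ is an order in a product of matrix algebras over $\Q$, and such an order has finite $K_1$ \cite[Chapter X]{Bass}. Thus, for suitable $k$ and $k'$, each $z_\ell^{\oplus k}\oplus1$ is a product of unipotent elements of $\GL_{k+k'}(R)$. Replace $\sigma$ by $\sigma^{\oplus k}\oplus\beta^{\oplus k'}$. We may now assume that each $z_\ell$ is a product of $r-1$ unipotent matrices commuting with $L$.

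\smallskip
{\bf A finite cover.} Apply Lemma~\ref{l:sep} to $G_1$, and let $\Theta_0$ be the image of $T_0$ in $\Theta=T/N$. No circle covered by a line of $\cL$ lies in $\Theta_0$.

The cover of $\Theta$ with fundamental group $\pi_1\Theta_0$ consists of $\Theta_0$ with trees attached. There, the circles lift to lines with bounded overlaps. Finitely many of these lines meet $\Theta_0$, each in one arc. Orient each of them, and mark $r$ edges on it after its exit from $\Theta_0$, far from $\Theta_0$ and from one another. A line through a marked edge, other than its own line, then meets neither $\Theta_0$ nor another marked edge.

Double cosets of finitely generated subgroups of a free group are separable \cite{Min1}. So there is a finite intermediate cover $\Theta'=T/G'$ in which a large neighbourhood $\Omega$ of $\Theta_0$ embeds, and in which each lifted circle meets $\Omega$ as at most one of those lines does. By taking a further homology cover, trivial over $\Theta_0$, we can make the lengths of the circles as divisible as we wish.

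Consider an oriented circle of $\Theta'$ through $\Theta_0$. By Lemma~\ref{l:sep}(2), the lines that cover it and meet $T_0$ lie in one $G_0$-orbit. By divisibility, each of them is translated by an element $s\in G'$ that goes exactly once around the circle, and we can choose these elements conjugate under $G_0$. In particular, $\beta(s)$ depends only on the circle. Label the $r$ marked edges of the circle by unipotent matrices commuting with $L$ whose product is $\beta(s)z_\ell$.

\smallskip
{\bf The representation.} We define a $G'$-equivariant local system on $T$ with fiber $V$. The action is given by $\sigma$ over $T_0$, and by $\beta$ outside $G'T_0$. The transport is $I_e$ along an edge $e$ directed into $T_0$. It is the label along a marked edge, and the identity along the other edges of $T_0$ and of the complement of $G'T_0$. Let $\lambda$ be the action of $G'$ on flat sections.

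For $s$ as above, $\lambda(s)^{-1}$ is conjugate to $z_\ell h_\ell$, so it is quasi-unipotent. The stabilizer of $\ell$ is virtually generated by $s$ and by the pointwise stabilizer of $\ell$. The latter is trivial or cyclic, commutes with $s$, and acts unipotently. So every translation of $\ell$ is quasi-unipotent.

A circle that misses $\Theta_0$ carries at most one label, which commutes with $\beta$. So the corresponding translations are unipotent. Hence $\lambda$ is $S$-tame, and it remains to induce it.
\end{proof}

\section{Cyclic splittings}\label{s:cyc}

\subsection{A matrix coefficient}
Let $P$ be free-by-cyclic, and let $t\in P$ satisfy $\chi(t)\ne0$. Denote by $\mathrm{Per}(t)$ the group of elements of $\ker\chi$ that commute with a power of $t$. When it is infinite cyclic, generated by $a$, the group $E_t=\langle t^2,a\rangle$ is $\Z^2$. We then let $W_t$ be its representation
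\[
t^2\mapsto1,\qquad a\mapsto\begin{pmatrix}1&1\\0&1\end{pmatrix}.
\]

\begin{lem}\label{l:git}
Let $\tau\colon P\to\GL(V)$ be faithful, with $\tau(t^m)$ unipotent. If $W_t$ is defined, assume that it is virtually a summand of $\tau|_{E_t}$. Then there is an integer polynomial function $\Phi\ge0$ on $\GL(V)$, bi-invariant under $\tau(t^m)$ and zero at $1$, such that the zeros of $\Phi\circ\tau$ lie in a cyclic subgroup of $P$.
\end{lem}

\begin{proof}
Put $N=\log\tau(t^m)$. Choose a morphism $\iota\colon\SL_2(\C)\to\GL(V\otimes\C)$ sending the upper unipotent group onto $U=\exp(\C N)$. Let $D$ be the image of the diagonal torus. Let $R$ be the unipotent radical of the parabolic subgroup defined by its weights.

We claim that if $g$ and $1$ are not separated by $U$-bi-invariant regular functions, then $g\in DR$. Let $\SL_2\times\SL_2$ act on $\GL(V\otimes\C)\times\C^2\times\C^2$, by left and right translations on the first factor. No invariant separates $(g,e_1,e_1)$ from $(1,e_1,e_1)$. So the orbit closure of $(g,e_1,e_1)$ contains the closed orbit of $(1,0,0)$.

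By the Hilbert--Mumford criterion \cite{Kempf}, this closed orbit is reached along a one-parameter subgroup. Both components of that subgroup contract $e_1$, so they are conjugate by upper unipotent matrices to positive powers of $d_\epsilon=\mathrm{diag}(\epsilon,\epsilon^{-1})$. Thus, for some $g'\in UgU$ and $p,q>0$, the element $\iota(d_\epsilon)^pg'\iota(d_\epsilon)^{-q}$ converges to a point of $\iota(\SL_2)$. The limit conjugates $\iota(d_\epsilon)^q$ to $\iota(d_\epsilon)^p$. Hence $p=q$ and the limit lies in $D$, which proves the claim.

The bi-invariant functions vanishing at $1$ generate an ideal. Finitely many of them, with integer coefficients, generate it. Let $\Phi$ be the sum of their squares. The zeros of $\Phi\circ\tau$ lie in the solvable group $\Sigma=\tau^{-1}(DR)$, so it suffices to show that $\Sigma\cap\ker\chi$ is trivial.

Otherwise this group is infinite cyclic. The centralizer of $N$ normalizes $DR$, so $\mathrm{Per}(t)$ normalizes $\Sigma\cap\ker\chi$. It also contains it, because $t^m\in\Sigma$. Hence $\mathrm{Per}(t)=\langle a\rangle$. Some power of $\tau(a)$ then lies in $R$ and commutes with $N$. It acts trivially on $\ker N/(\ker N\cap\mathrm{im}\,N)$, which has weight zero. This contradicts the presence of the summand $W_t$.
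\end{proof}

\subsection{Proof of Theorem B in case (III)}
For each pair of elliptic elements $s,s'\in S\setminus F$, choose non-trivial powers with the same value of $\chi$, and add an edge whose stable letter conjugates one power to the other. Extend $\chi$ by zero on these letters. Its kernel is a finite graph of finitely generated free groups with trivial edge groups. So the enlarged group is again as in (III), with the same vertex groups, and we may replace $G$ by it.

Let $S^+$ consist of the following elements: those of $S$; the new stable letters; generators of the edge groups; a generator of $E\cap F$ for each given $E$; and one conjugating element for each pair in $S$ having conjugate non-trivial powers. Define $\cL$ using $S^+$.

For each orbit representative $v$, apply Theorem~B to $G_v$ with the following data.
\begin{itemize}
\item The finite set contains generators of the incident edge groups up to conjugacy, and conjugates in $G_v$ of the elements of $S^+$ that have one. For each $G_v$-orbit of lines of $\cL$ through $v$, it also contains generators of the stabilizers of the two edges of a representative at $v$.
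\item The pairs are the $(E_t,W_t)$ for these edge generators $t$, and conjugates of those given pairs $(E,W)$ for which $E$ fixes a vertex of $Gv$.
\end{itemize}
Lemma~\ref{l:loc} applies to the resulting representation $\sigma_v$, with $T_0=\{v\}$ and $G_1$ deep. Summing over $v$, we get an $S^+$-tame representation $\tau$ of $G$ which virtually contains each $\sigma_v$ as a summand. It is faithful on the vertex groups, since these are torsion-free.

For an edge $e$, add the functions given by Lemma~\ref{l:git} for its two endpoints, and call the sum $\Phi$. By Remark~\ref{r:sep}, if $G_1$ is deep and $v$ is an endpoint of $e$, the zeros of $\Phi\circ\tau$ in $G_1\cap G_v$ are exactly the elements of $G_1\cap G_e$. We also choose $G_1$ so that $T/G_1$ has no loop edge and satisfies Lemma~\ref{l:sep}(1). Set
\[
c(ge,g'e)=\Phi(\tau(g^{-1}g'))\qquad(g,g'\in G_1).
\]
Use conjugate formulas on the other $G_1$-orbits, and put $c=1$ on edges in different orbits. This kernel is carried by lattices of functions on $G$ spanned by translates of $\Phi\circ\tau$. These are subrepresentations of sums of tensor products of $\tau$ and $\tau^*$, so they are $S^+$-tame, and we add them to $\tau$. Proposition~\ref{p:bend} now gives a faithful $S^+$-tame representation $\rho$.

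Property (B3) holds for those $E$ that fix a vertex. For any other $E$, the generator $a$ of $E\cap F$ is loxodromic, because $F$ acts freely on edges. By Lemma~\ref{l:sep}(1), some morphism $\psi$ from a finite index subgroup to $\Z$ is non-zero on a power of $a$. Then $(\chi,\psi)$ is virtually injective on $E$, so $W$ virtually extends to a unipotent virtual representation of $G$. We induce it and add it to $\rho$.

Finally, apply Corollary~\ref{c:bal} with $G'=N$ as in Lemma~\ref{l:sep}. Suppose that $[gsg^{-1}]=[s']$, and project this equality to $H_1(T/N;\Q)$. There are two possibilities.
\begin{itemize}
\item Both elements are elliptic.
\item Their axes cover the same circle, at the same speed relative to $\chi$. Then the axes are in the same orbit. Since $F$ acts freely on edges, $s$ and $s'$ have conjugate powers.
\end{itemize}
In both cases an element of $S^+$ conjugates a power of $s$ to a power of $s'$, so $L_s\approx L_{s'}$. This proves (a) and (b). \qed

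\Part{III}

\section{Extending peripheral representations}\label{s:ext}

\subsection{Dehn fillings}
Let $G$ be finitely presented, torsion-free, and hyperbolic relative to a finite family $\cQ$ of infinite, finitely generated, residually finite subgroups. Write $G_w$ for the stabilizer of a parabolic point $w$.

A {\bf filling} is a quotient $G/K$, where $K$ is normally generated by finite index normal subgroups of the members of $\cQ$. We denote by $K_w\le G_w$ the conjugates of these subgroups. We call $(G,\cQ)$ {\bf admissible} if there are arbitrarily deep fillings that are hyperbolic and virtually compact special. A subgroup is {\bf full} if it is relatively quasiconvex and meets each $G_w$ in a trivial or finite index subgroup. We use the following results.
\begin{enumerate}
\item[(D1)] For deep fillings, $K\cap G_w=K_w$, and $K$ is the free product of the $K_w$ over suitable representatives of the $K$-orbits of parabolic points \cite{Osin,Sun}.
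\item[(D2)] If $J$ is full, then for deep fillings its image is quasiconvex, and $J\cap K$ is generated by the $K_w$ contained in $J$ \cite[\S4]{AGM}.
\item[(D3)] In an admissible pair, double cosets of full subgroups are separable. Indeed, an element outside such a double coset stays outside it in deep fillings \cite[\S6]{GM}, where double cosets of quasiconvex subgroups are separable \cite{HW,Min1}.
\item[(D4)] If $G$ acts relatively geometrically on $X$, the wall stabilizers are full. For all deep fillings, $X/K$ is a CAT(0) cube complex and $G/K$ is virtually compact special. Cusped hyperbolic $3$-manifold groups have such actions \cite{EG1,EG2,Agol}.
\item[(D5)] An admissible pair remains admissible when we add to $\cQ$ finitely many non-conjugate maximal cyclic subgroups generated by non-parabolic elements. To see this, first fill the old peripheral subgroups \cite{Osin}, and then apply the malnormal special quotient theorem \cite{Wise}.
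\end{enumerate}

\subsection{Periodic cuts}
The {\bf frontier} of a set $U$ of vertices is the set of edges with exactly one endpoint in $U$. The next proof is a variation on Scott's reflection trick \cite{Scott}.

\begin{lem}\label{l:cut}
Let $\Gamma$ be hyperbolic and virtually compact special, and let it act properly and cocompactly on a connected graph. Let $A,B\subset\partial\Gamma$ be disjoint and closed. There are a quasiconvex subgroup $H$ and an $H$-invariant set of vertices $U$, with $H$-finite frontier, such that $U$ contains all vertices near $A$ and no vertex near $B$.
\end{lem}

\begin{proof}
We may change the graph and pass to a finite index subgroup. By \cite{HW}, we may then assume that $\Gamma$ lies in a right-angled Coxeter group and acts cocompactly on a convex subcomplex $\Sigma_0$ of the Davis complex $\Sigma$.

Take a continuous function $f$ on $\Sigma_0\cup\partial\Gamma$, equal to $1$ on $A$ and to $0$ on $B$. By hyperbolicity, $f$ oscillates by less than $1/10$ on every convex set far from a base point. Let $D\subset\Sigma_0$ be a compact convex subcomplex containing a very large ball, and let $\pi$ be the nearest point projection to $D$. Colour a vertex of $D$ red if $f\ge1/2$, and blue otherwise.

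A wall of $\Sigma$ bounding $D$ is {\bf mixed} if it is adjacent to vertices of $D$ of both colours. Let $R$ be the group generated by the reflections in the mixed walls. The intersection $\Omega$ of their half-spaces containing $D$ is a strict fundamental domain for $R$. Colour $\Omega$ through $\pi$, and extend the colouring $R$-invariantly.

A two-coloured edge of $\Omega$ lies in $D$, since otherwise a mixed wall would separate it from $D$. So all two-coloured edges lie in $RD$, which is locally convex, hence convex. The group $H=R\cap\Gamma$ acts cocompactly on $RD\cap\Sigma_0$, so it is quasiconvex.

Let $U$ be the set of red vertices of $\Sigma_0$. Beyond a mixed wall, $f$ is close to $1/2$. Any other vertex $x$ has the colour of $\pi(x)$, and $|f(x)-f(\pi(x))|<1/10$. So $U$ has the required properties.
\end{proof}

\subsection{The extension theorem}

\begin{thm}\label{t:ext}
Let $(G,\cQ)$ be admissible, $v$ a parabolic point, and $J$ a full subgroup with $J\cap G_v=1$. Let $\Lambda$ be a group, and $\sigma$ a morphism from a finite index subgroup of $G_v$ to $[\Lambda,\Lambda]$. Assume that $\sigma$ factors through $\Z$, or that the pair $(G,\cQ)$ has cohomological dimension at most $2$.

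Then there are arbitrarily small finite index subgroups $G'\le G$ with a morphism $\lambda\colon G'\to\Lambda$ which equals $\sigma$ on $G'\cap G_v$, is trivial on $G'\cap G_w$ for $w\notin G'v$, and is virtually trivial on $J$.
\end{thm}

\begin{proof}
Choose a deep virtually special filling $\Gamma=G/K$. By (D3), we may assume that $Kv$ contains no parabolic point of $J$. By (D1), there is a morphism $r\colon K\to\Lambda$ equal to $\sigma$ on $K_v$ and trivial on $K_w$ for $w\notin Kv$. By (D2), it is trivial on $J\cap K$.

Let $X$ be a triangulated Cayley $2$-complex of $G$ with the peripheral cosets coned off, and identify the cone points with the parabolic points. The quotient $Y=X/K$ is simply connected, and $\Gamma$ acts properly and cocompactly on it. Let $\bar v$ be the image of $v$. Then $r$ defines a principal $\Lambda$-covering $\xi$ of $Y\setminus\{\bar v\}$.

Since $Y$ is hyperbolic and simply connected, two points close to a boundary point are joined close to it, and a loop close to it is null-homotopic close to it. Hence $\xi$ extends over $\partial\Gamma$.

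Let $H_0$ be the image of $J$. Map a Cayley graph of $J$ equivariantly to the Cayley graph of $G$, and let $Z_0\to Y$ be the quotient by $J\cap K$. This is a quasi-isometric embedding. The covering $\xi$ has a section along $Z_0$, which extends to the limit set $C_0$ of $H_0$.

\smallskip
{\bf Step 1: the covering at infinity.} We claim that $\xi|_{\partial\Gamma}$, with its section over $C_0$, is pulled back by a map from $(\partial\Gamma,C_0)$ to a pointed finite wedge of circles with monodromies in $[\Lambda,\Lambda]$. This is clear if $\sigma$ factors through $\Z$.

In the other case, the kernel $\Delta$ of the augmentation $\bigoplus_{Q\in\cQ}\Z[G/Q]\to\Z$ has projective dimension at most $1$. By (D1), $H_1(K;\Delta)=0$, and $H_0(K;\Delta)$ is the analogous kernel for $\Gamma$. So a torsion-free finite index subgroup of $\Gamma$ has cohomological dimension at most $2$, and $\dim\partial\Gamma\le1$ by \cite{BM}. The claim follows by taking the nerve of a fine open cover.

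Write each monodromy as a product of commutators. This replaces our map by a map to another wedge, whose projection to each circle lifts to a real function. Cut these real functions at the integers, and collapse a neighbourhood of the base point of the wedge. We obtain elements $M_1,\dots,M_m\in\Lambda$ and continuous functions $f_j\colon\partial\Gamma\to[0,1]$ with two properties.
\begin{itemize}
\item The closures $C_j$ of the sets $\{0<f_j<1\}$ are disjoint from one another and from $C_0$.
\item The covering $\xi$ is pulled back from the wedge with monodromies $M_j$, by the map whose $j$-th coordinate is $f_j$ modulo $1$.
\end{itemize}
This description extends to a neighbourhood of $\partial\Gamma$ in $Y\cup\partial\Gamma$.

\smallskip
{\bf Step 2: periodic approximation.} Apply Lemma~\ref{l:cut} to $f_j^{-1}(1)$ and $f_j^{-1}(0)$, obtaining $H_j$ and $U_j$. Let $u_j$ be the piecewise affine extension of the indicator of $U_j$. Let $Z_j$ be the union of the closed simplices on which $u_j$ is not constant. The group $H_j$ acts cocompactly on $Z_j$, whose limit set lies in $C_j$; if $Z_j$ is empty, we take $H_j=1$.

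Near infinity, the linear homotopies from $f_j$ to $u_j$ have disjoint supports, which avoid $Z_0$. So there is a finite subcomplex $D$, containing $\bar v$ and all the $Z_i\cap Z_j$ with $i\neq j$ in its interior, such that on the complement of this interior $\xi$ is given by the $u_j$ in place of the $f_j$. There, the section along $Z_0$ is the constant one.

\smallskip
{\bf Step 3: separation of the translates.} Choose deep torsion-free finite index subgroups $H'_j\le H_j$, for $0\le j\le m$. The limit sets of the $H_j$ are disjoint, so reduced words in the $H'_j$ label uniform quasi-geodesics (see \cite{Gitik}). Hence $\mathcal H=\langle H'_0,\dots,H'_m\rangle$ is a quasiconvex free product, and for $\gamma\in\mathcal H$,
\begin{gather*}
\gamma D\cap D\ne\emptyset\Rightarrow\gamma=1,\qquad
\gamma D\cap Z_j\ne\emptyset\Rightarrow\gamma\in H'_j,\\
\gamma Z_i\cap Z_j\ne\emptyset\Rightarrow\gamma\in H'_jH'_i .
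\end{gather*}
The elements of $\Gamma$ violating these implications lie in finitely many double cosets $\mathcal H\gamma\mathcal H$ with $\gamma\notin\mathcal H$. Since $\mathcal H$ is separable \cite{HW}, the implications hold in a torsion-free finite index subgroup $\Gamma'\supset\mathcal H$. We can make all these choices so that the preimage $G'$ of $\Gamma'$ lies in any prescribed finite index subgroup of $G$.

\smallskip
{\bf Step 4: conclusion.} Outside the interior of $\Gamma'D$, distinct translates of the $Z_j$ are disjoint. There, the translates of the $u_j$ define a $\Gamma'$-invariant map to the wedge, hence an equivariant covering. It agrees with $\xi$ on the frontier of $D$, so we can extend it over $\Gamma'(D\setminus\{\bar v\})$ by translates of $\xi$.

Pull this covering back to $X$, and extend it over $G'v$ by letting $K_v$ act through $\sigma$ on the fiber at $v$. We get a $G'$-equivariant principal covering of the simply connected space $X$, that is, a morphism $\lambda\colon G'\to\Lambda$. Since $G'\cap G_w=K_w$ for all $w$, it has the required restrictions to parabolic subgroups. The covering has an $H'_0$-invariant section along $Z_0$, so $\lambda$ is trivial on the preimage of $H'_0$ in $J$.
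\end{proof}

\section{The two remaining cases}\label{s:exp}

\subsection{A reduction}
In case (I), the pair $(G,\{P_i\})$ is admissible by (D4). In case (II), $G$ is hyperbolic relative to the $P_i$ by Dahmani's combination theorem \cite{Dahmani}. Its deep fillings are graphs of groups with finite edge groups, whose vertex groups are finite or are deep fillings of $M$. They are virtually compact special by (D4) and \cite{Wise}, so the pair is again admissible.

Using (D5), enlarge $\{P_i\}$ by cyclic groups to a family $\cQ$ for which every non-trivial element of $S$ is parabolic. Each given $E$ lies in a conjugate of some $P_i$. For each conjugate of $P_i$ containing a non-trivial element of $S$ or one of the $E$, fix one element that conjugates it to $P_i$, and transport these data to $P_i$. In case (II), add generators of the edge groups to the resulting finite set.

Call a representation $\sigma_i$ of $P_i$ {\bf adapted} if it satisfies Theorem~B for these data.

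\begin{lem}\label{l:red}
It suffices to find a faithful $S$-tame representation $\rho$ of $G$ and adapted representations $\sigma_i$ such that, virtually, $\rho|_{P_i}$ contains $\sigma_i$ as a summand and is a sum of tensor products of $\sigma_i$, $\sigma_i^*$ and $\chi$-representations.
\end{lem}

\begin{proof}
Properties (B1) and (B3) hold. Let $s,s'\in S\setminus F$ fix the parabolic points $v,v'$. Then $L_s\approx L_{s'}$ if $v=v'$, and $L_s\cong L_{s'}$ if $v'\in Gv$.

Suppose that $v\ne v'$. Apply Theorem~\ref{t:ext} with $J=1$, with $\Lambda$ the infinite dihedral group, and with $\sigma=2\chi$ taking values in its translation subgroup. Since $G_v$ is separable, we may require that $v'\notin G'v$. On a subgroup of index at most $2$ in $G'$ we get a morphism to $\Z$. It is non-zero on a power of $s$ and zero on powers of $s'$. If $v'\notin Gv$, it is zero on powers of all conjugates of $s'$. So the hypotheses of Corollary~\ref{c:bal} hold for a deep subgroup.
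\end{proof}

\subsection{Case (I)}
The pair $(G,\cQ)$ has cohomological dimension at most $2$. Indeed, represent $\varphi$ on a graph in which the free factors are carried by disjoint invariant subgraphs. Its mapping torus is an aspherical $2$-complex in which the $P_i$ are carried by disjoint subcomplexes. The cyclic subgroups are accounted for by attaching cylinders.

Let $X$ be the cube complex, subdivided so that there are no inversions. Choose adapted representations $\sigma_i$ on lattices $V_i$ of rank at least $3$, so that $\SL(V_i)$ is perfect.

A {\bf corner} is a triple $(x,\epsilon,\epsilon')$, where $x$ is a vertex with infinite stabilizer and $\epsilon,\epsilon'$ are edges at $x$ with trivial stabilizers that are equal or span a square. There are finitely many orbits of corners. Fix one. Let $G_v\supset G_x$ be the corresponding parabolic group, let $h,h'$ be the walls dual to $\epsilon,\epsilon'$, and let $H,H'$ be their stabilizers. These two groups are full and meet $G_v$ trivially.

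By (D3), there is a finite index normal subgroup $G_2$ such that $G_2v$ contains no parabolic point of $H$ or $H'$. Put
\[
J=\langle H\cap G_2,\ H'\cap G_2,\ H\cap H'\rangle .
\]
Since $H\cap H'$ is separable, the combination theorem of \cite{Yang} applies when $G_2$ is deep. It states that $J$ is relatively quasiconvex, and that its parabolic subgroups are $J$-conjugate into $H$ or $H'$. So $J$ is full. As $J\subset G_2(H\cap H')$, we also have $J\cap G_v=1$.

Theorem~\ref{t:ext} gives a virtual representation $\lambda$ of $G$ which virtually equals the appropriate conjugate of $\sigma_i$ on $G_v$. It is $S$-tame, because the elements of $S$ are parabolic. On some finite index normal subgroup $G_3$, it is faithful on $G_3\cap G_v$, and trivial on $G_3\cap H$ and $G_3\cap H'$.

Choose one $G_3$ that works for all corners. Let $\tau$ be the sum of the representations induced from these $\lambda$, and from one such $\lambda$ with $J=1$ for each $P_i$. By (D3), (D4) and Remark~\ref{r:coh}, there is a finite index normal subgroup $G_1\le G_3$ with the following properties.
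\begin{itemize}
\item The complex $X/G_1$ is special, and (1) and (2) of Proposition~\ref{p:bend} hold.
\item Each $G_1\cap G_v$ fixes all cells whose stabilizer is infinite and contained in $G_v$.
\item For each corner, if $g\in G_1$ and $gh'$ equals or crosses $h$, then $g\in(G_3\cap H)(G_3\cap H')$.
\end{itemize}

For each corner, define a kernel supported on $G_1h\times G_1h'$ by
\[
(gh,g'h')\mapsto\|\lambda(g^{-1}g')-1\|^2,
\]
where $\|\cdot\|^2$ is the sum of the squares of the entries. It vanishes on equal or crossing pairs. Let $c$ be the sum of these kernels, of their conjugates under $G/G_1$, and of the indicator of the pairs of walls whose images in $X/G_1$ are distinct and disjoint.

Consider two osculating walls, dual to edges $\epsilon,\epsilon''$ at a vertex $x$, whose images are equal or cross. By specialness, the images of $\epsilon$ and $\epsilon''$ are equal or span a square. So $\epsilon''=p\epsilon'$, where $p\in G_1\cap G_x$ and the edges $\epsilon,\epsilon'$ are equal or span a square. Since the two walls are disjoint, $p$ fixes neither $\epsilon$ nor $\epsilon'$. Thus $(x,\epsilon,\epsilon')$ is a corner and $\lambda(p)\ne1$. Hence $c$ is positive on osculating pairs, and we conclude by Proposition~\ref{p:bend} and Lemma~\ref{l:red}. \qed

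\subsection{Case (II)}
In this subsection, a representation of a finite index subgroup of $M$ is {\bf tame} if it is quasi-unipotent on the cusp groups and on the powers of conjugates of $S$ that this subgroup contains.

\begin{lem}\label{l:cusp}
Let $M'\le M$ have finite index, let $E$ be a cusp group of $M'$, and let $W$ be a unipotent virtual representation of $E$. There is a tame representation of $M'$ which is virtually the sum of $W^{\oplus m}$ and a $\chi$-representation on $E$, for some $m\geq1$, and virtually a $\chi$-representation on each other cusp. If $W$ is itself a $\chi$-representation, the additional $\chi$-representations can be taken trivial.
\end{lem}

\begin{proof}
Give $M'$ the admissible peripheral structure consisting of its cusps and of the cyclic groups coming from $S$. If $W$ is a $\chi$-representation, it factors through $\Z$. Add a trivial summand to reach a perfect group $\SL(V)$, apply Theorem~\ref{t:ext}, and induce.

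In general, $W$ is virtually given by commuting matrices $a\mapsto A$ and $t\mapsto\exp(\chi(t)L)$, with $a\in F$. Put $V_k=(A-1)^kW$. Let $\iota\colon V_{k+1}\to V_k$ be the inclusion and $\pi\colon V_k\to V_{k+1}$ the map $A-1$. Both commute with $L$. By Whitehead's lemma,
\[
A|_{V_k}\oplus A^{-1}|_{V_{k+1}}=(1+\iota\pi)\oplus(1+\pi\iota)^{-1}
\]
is a product of elementary block matrices commuting with $L$. Since $V_k=0$ for large $k$, the same holds for $A\oplus1$ on $\bigoplus V_k$. After we add a second copy of this lattice, each elementary matrix becomes a commutator. So $A\oplus1\in[\Lambda,\Lambda]$, where $\Lambda$ is the centralizer of the extension $\widetilde L$ of $L$ to this larger lattice.

Apply Theorem~\ref{t:ext} to $a^it^j\mapsto(A\oplus1)^i$, multiply the result by $\exp(\chi\widetilde L)$, and induce.
\end{proof}

Let $\theta$ be a faithful tame representation of $M$, given by Corollary~\ref{c:M}. By (B3), there are adapted representations $\sigma_i$ that virtually contain $\theta|_E$ as a summand for every incident edge group $E$.

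Choose a finite index normal subgroup $G_1$ such that the lines of $\cL$ are immersed in $T/G_1$ and this graph has girth at least $10$. The ball of radius $4$ around a vertex of type $M$ is then a tree. We put representations on its vertex groups, so that they are virtually isomorphic along each edge. Whenever Lemma~\ref{l:cusp} introduces a multiplicity $m$, we multiply all earlier representations by $m$.
\begin{itemize}
\item At the center, start with $\theta$. By Lemma~\ref{l:cusp}, we can add representations so that each cusp carries a multiple of $\sigma_i|_E$ plus a $\chi$-representation.
\item At distance $1$, put this multiple of $\sigma_i$ plus this $\chi$-representation.
\item At distance $2$, apply Lemma~\ref{l:cusp} to the representation of the incoming edge group. It introduces a $\chi$-representation on that edge, which we add at all previously treated vertices. The outgoing edges now carry $\chi$-representations.
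\item At distance $3$, put these $\chi$-representations.
\item At distance $4$, use the last assertion of Lemma~\ref{l:cusp}, adding trivial summands at the previously treated vertices. The outgoing edge groups now have finite image.
\end{itemize}
Replace $G_1$ by a deep subgroup. By Remark~\ref{r:sep}, the virtual isomorphisms become isomorphisms and the outgoing edge groups act trivially. So we can glue the vertex representations over a component $T_0$ of the preimage of the ball. Lemma~\ref{l:loc} applies with $L=0$. It gives an $S$-tame representation $\tau$ of $G$, faithful on all vertex groups, whose restriction to $P_i$ is virtually a positive multiple of $\sigma_i$ plus a $\chi$-representation.

It remains to find a kernel on the edges of $T$. Choose equivariantly generators $a_e$ of the groups $G_e\cap F$, and an integer $k\geq1$ such that the matrices $A_e=\tau(a_e^k)$ are unipotent. Put
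\[
c(e,e')=\sum_{w}\bigl(\mathrm{tr}\,w(A_e,A_{e'})-\dim\tau\bigr)^2 .
\]
Here $w$ runs over finitely many positive words, chosen so that the corresponding trace equations imply those for all positive words. This kernel is carried by a sum of tensor powers of $\tau\oplus\tau^*$, and $c(e,e)=0$.

Let $v$ be an endpoint of $e$, and suppose that $g\in G_v$ satisfies $c(e,ge)=0$. By Kolchin's theorem, $A_e$ and $A_{ge}$ generate a nilpotent group. Since $\tau$ is faithful on $G_v$ and $F$ is free, $g$ normalizes the maximal cyclic subgroup of $F$ containing $a_e$. This normalizer contains $G_e$ with finite index. Hence, for deep $G_1$, we have $c(e,ge)>0$ for all $g\in(G_1\cap G_v)\setminus G_e$.

Choose such a $G_1$ that satisfies Lemma~\ref{l:sep}(1) and has no loop edge in $T/G_1$. Add to $c$ the indicator of the pairs of edges in different $G_1$-orbits. Proposition~\ref{p:bend}, applied to $\tau\oplus\tau^*$, and Lemma~\ref{l:red} settle case (II). This completes the proof of Theorems~A and~B. \qed

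\Part{IV}

\section{Complements and a question}\label{s:q}

\subsection{Discrete representations}
By Theorem~A, every free-by-cyclic group is a discrete subgroup of some $\SL_N(\mathbf R)$. It therefore acts properly on a symmetric space of non-compact type. For Gersten's group, such an action necessarily involves parabolic isometries. Theorem~B shows that any finitely many prescribed elements can be made quasi-unipotent.

\subsection{Dimension}
Our proof passes to finite index subgroups provided by separability, so it gives no useful bound on $N$.

\medskip
{\bf Question.--} Can $N$ be bounded in terms of the rank of $F$ and of the word length of $\varphi$ by an elementary recursive function?

\end{document}
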